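# Every reconfiguration problem is an H-recolouring problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a fixed graph H, the problem Recol(H) asks whether two homomorphisms G → H can be transformed into each other by changing one vertex at a time. It has been conjectured that Recol(H) is always in P or PSPACE-complete. We show that this conjecture is false unless P = PSPACE. In fact, every reachability problem in an undirected graph with polynomial-time adjacency is polynomial-time equivalent to Recol(H) for some finite H, which can be chosen bipartite or reflexive. In particular, Recol(H) can be NP-complete, coNP-complete, or equivalent to Graph Isomorphism.

## 1. Introduction

Let G and H be finite graphs or digraphs. An *H-colouring* of G is a homomorphism G → H. A *move* changes the colour of one vertex and yields another H-colouring. Write α ∼ β if α and β are joined by a sequence of moves. The problem Recol(H) asks, given (G, α, β), whether α ∼ β. It lies in PSPACE, and it is defined in the same way for any finite relational structure. Some authors require a looped vertex to move to an adjacent colour. Our results hold under either convention.

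### Previous results

Gopalan, Kolaitis, Maneva and Papadimitriou [5] proved a P versus PSPACE-complete dichotomy for Boolean structures with constants. Schwerdtfeger [14] corrected its boundary. For graphs, the main known cases are these.

- Recol(K₃) is in P [3], and Recol(K_k) is PSPACE-complete for k ≥ 4 [1]. This dichotomy extends to circular cliques [2].
- Recol(H) is in P if H is loopless and has no 4-cycle [15].
- Recol(H) is in P if H is reflexive (looped at every vertex) and has girth at least 5 [9], or more generally is reflexive and has no 4-cycle [12].
- Recol(H) is PSPACE-complete for K₂,₃-free quadrangulations of the sphere other than C₄ [8].

Further tractable digraphs and structures appear in [10, 6]. To my knowledge, every previously classified target is in P or PSPACE-complete. Mühlenthaler, Siggers and Suzan state the expected general answer.

**Conjecture** [12, Conjecture 2]. For every graph H, Recol(H) is polynomial-time solvable or PSPACE-complete.

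They also leave open an analogue of the Feder–Vardi reduction: is the recolouring problem of every relational structure polynomially equivalent to that of a digraph, or of a reflexive graph?

### New results

Let E be a symmetric, polynomial-time decidable relation between nonempty binary strings of equal length. Write x ≈ y if an E-path, possibly of length zero, joins x to y. We call R = {(x,y) : x ≈ y} a *reconfiguration problem*. Every Recol problem has this form, up to encoding: a string holds the instance and a colouring, and E changes only the colouring.

A *monotone reduction* to R computes, in polynomial time, an AND/OR formula whose value is the answer and whose leaves are constants or queries to R. It is a special case of a Turing reduction.

**Theorem 1.** For every reconfiguration problem R there are a loopless bipartite graph H and a reflexive graph H° such that:

1. R reduces to each of Recol(H) and Recol(H°) by a polynomial-time many-one reduction.
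2. Each of Recol(H) and Recol(H°) reduces to R by a monotone reduction.

Both graphs can be computed from a machine for E and a polynomial bound on its running time.

**Theorem 2.** The following hold for bipartite targets, and also for reflexive targets. Equivalence means polynomial-time Turing equivalence.

- **(a)** The conjecture holds if and only if P = PSPACE. If P ≠ PSPACE, there are infinitely many pairwise inequivalent problems Recol(H) that are neither in P nor PSPACE-hard.
- **(b)** For every k ≥ 1, some Recol(H) is many-one complete for Σₖᵖ, and some is many-one complete for Πₖᵖ. This includes NP and coNP.
- **(c)** Some Recol(H) is equivalent to Graph Isomorphism.
- **(d)** The recolouring problem of every finite relational structure is equivalent to some Recol(H).
- **(e)** If P ≠ PSPACE, it is undecidable whether a given H has Recol(H) in P. This holds even under the promise that Recol(H) is in P or PSPACE-complete.

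### Method

Machines can be simulated by recolouring suitable input graphs [16]. The difficulty in Theorem 1 is the upper bound, which must cover all input graphs and all colourings.

We start from Schwerdtfeger's *self-implicating sets* [14, Section 4.1]. A component of the solution graph of a Horn formula is determined by a set of variables that hold one another at 1, and all other variables can be switched off. Section 2 builds a two-sided version of this mechanism into the target graph. Only vertices supported from both sides survive.

On the surviving vertices, our target forces a deterministic computation (Sections 3 and 4). This computation either stops within quadratically many steps or runs forever (Section 5). In the second case, queries to R determine its long-term behaviour (Section 6).

We also use three classical ideas: self-stabilisation [4], undirected simulation of deterministic computation [11], and synchronisation of cellular automata by phases modulo 3 [13].

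## 2. Self-supporting sets

A digraph is *smooth* if every vertex has an in-neighbour and an out-neighbour.

Let D be any digraph. Form D⁺ by adding vertices σ and τ, with arcs σ → a and a → τ for every vertex a of D⁺. Give σ *level* 0, the vertices of D level 1, and τ level 2. Levels never decrease along arcs.

Let H have vertex set ℤ₆ × V(D⁺), with (i,a) adjacent to (i+1,b) whenever a → b in D⁺. This graph is loopless and bipartite. Obtain H° by making each layer {i} × V(D⁺) a reflexive clique. The first coordinate maps H to the cycle C₆, and H° to the reflexive C₆. We call this cycle the *base*.

**Lemma 3.** Recol(H) and Recol(H°) reduce monotonically to Recol(D) on smooth inputs. Conversely, Recol(D) on directed cycles of length divisible by 6 reduces many-one to both.

*Proof.* We treat both targets together. Let α = (φ,a) be a colouring of a graph G. Define a digraph G_φ with an arc u → v whenever uv is an edge and φ(v) = φ(u)+1. Being a colouring means exactly that φ is a homomorphism to the base and that a is a homomorphism G_φ → D⁺.

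Call a vertex *cyclic* if it lies on a directed cycle of G_φ. Call a set of level-1 vertices *self-supporting* if it induces a smooth subdigraph of G_φ. Unions of such sets are self-supporting, so there is a largest one, K(α).

We claim that α ∼ β if and only if the following three conditions hold.

1. Their base colourings are equivalent.
2. They have the same cyclic vertices, with the same levels.
3. K(α) = K(β) =: K, their base colourings agree on K, and their D-colourings of G_φ[K] are equivalent.

*Necessity.* Consider one move, at a vertex v. If v has both an in-neighbour and an out-neighbour, their base colours force φ(v). So directed cycles are preserved. The level is constant on a directed cycle, and one move cannot change that constant.

If v ∈ K(α), its neighbours in K(α) force both its base colour and its level. Thus K(α) remains self-supporting after any move. Moves are reversible, so K is unchanged. On K, the move is trivial or is a move of D-colourings.

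*Sufficiency.* First lift a sequence of base moves from α to β.

In the loopless case, a vertex that has just changed base colour has no in-neighbour or no out-neighbour. Give it second coordinate σ or τ, respectively.

In the reflexive case, split the base moves into steps ±1. This is possible because a jump by ±2 requires all other neighbours to have the intermediate colour, and a jump by 3 requires that there be no other neighbours. After a step +1 the vertex has no out-neighbour, and we give it τ. After a step −1 it has no in-neighbour, and we give it σ. These moves follow edges of H°, as do all moves within a layer.

By necessity, the lifted moves preserve conditions 2 and 3. So we may assume that α and β have the same base colouring φ.

Call v *low* if every cyclic vertex that reaches v in G_φ has level 0. Call v *high* if it is not low and every cyclic vertex reachable from v has level 2. Paths of length zero count. By condition 2, these notions agree for α and β. In-neighbours of low vertices are low, and out-neighbours of high vertices are high.

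The remaining vertices are exactly K. Indeed, a remaining vertex lies on a walk from a cycle of level at least 1 to a cycle of level at most 1. The walk and both cycles therefore have level 1, and they form a self-supporting set. Conversely, each vertex of K reaches a cycle in K and is reached from one.

Cyclic low vertices already have second coordinate σ. Recolour the other low vertices to σ in topological order. Likewise, recolour the noncyclic high vertices to τ in reverse topological order. Do this in both α and β.

The two colourings now agree outside K. Every arc entering K comes from a vertex coloured σ, and every arc leaving K goes to a vertex coloured τ. These arcs impose no restriction, so the sequence in condition 3 completes the transformation. This proves the claim.

Condition 1 is decidable in polynomial time, by the results of [15] and [9, 12] quoted above. The set K is found by repeatedly deleting sources and sinks from the digraph induced by the level-1 vertices. This gives the first reduction.

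For the second, let v₀ → v₁ → ⋯ → v₀ be the cycle. Give vᵢ the base colour i mod 6 and forget the directions. Then K is the whole cycle, and the claim applies. ∎

## 3. A self-stabilising machine

Fix a reconfiguration problem R with adjacency relation E.

We use deterministic one-tape machines confined to N ≥ 1 cells. A step writes a symbol and attempts to move the head. At an end of the tape the move may be blocked, and the new state may depend on whether it was blocked. A *configuration of length N* consists of arbitrary tape contents, a head position and a state.

**Lemma 4.** There are an integer κ ≥ 4 and a machine M, with no halting configurations, that have the following properties. Put ν(N) = ⌊N^{1/κ}⌋. From a configuration C of length N one can compute in polynomial time a label λ(C) ∈ {0,1}^{ν(N)}, a positive integer T_N depending only on N, and a residue θ(C) modulo T_N, such that:

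- **(a)** λ(MC) ≈ λ(C) and θ(MC) = θ(C)+1.
- **(b)** For C and C′ of length N, we have MᵗC = MᵗC′ for all large t if and only if λ(C) ≈ λ(C′) and θ(C) = θ(C′).
- **(c)** Given N in unary and x ∈ {0,1}^{ν(N)}, one can compute in polynomial time a configuration C of length N with λ(C) = x and θ(C) = 0.

*Proof.* **Step 1: a map on words.** Let μ(x) be the lexicographically least string in the component of x. Put next(x) = x if x = μ(x). Otherwise let next(x) be the least neighbour of x that is closer to μ(x). By Savitch's theorem, next is computable in polynomial space.

Choose κ ≥ 4 so that E is decidable in time O(|x|^κ) and some machine M₁ computes next in space O(|x|^κ). Choose a constant b ≥ 2 so that the configurations of M₁ on inputs of length ν(N) can be stored in N base-b digits. On these inputs, M₁ halts within b^N − 1 steps.

Let Δ = {0,1} × {0,…,b−1}². A word w ∈ Δ^N has three tracks, which hold:

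- a string x, in the first ν(N) bits of the first track;
- a counter k modulo b^N;
- a work string u.

Define g(w) ∈ Δ^N as follows. Set the unused bits of the first track to 0, apply the appropriate rule below, and then increment k.

- If k ≠ 0, advance u by one step of M₁. Leave u unchanged if it is malformed or halted, or if its successor does not fit.
- If k = 0, test whether u is a halted configuration whose output y satisfies E(x,y). If so, replace x by y. In either case, reset u to the initial configuration of M₁ on the current x.

The map g is computable in polynomial time and linear space simultaneously. It preserves the component of x, whatever u contains.

Let w_x be the word with string x, unused bits 0, counter 1, and the initial configuration of M₁ on x. Every g-orbit reaches such a word, and b^N applications of g take w_x to w_{next(x)}. Hence the orbit of any word with string x reaches w_{μ(x)}, which has period exactly b^N.

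**Step 2: iterating g with a clock.** By tape compression, some machine M₂ transforms w into g(w) within the N cells. It takes at most (N+1)^J − 1 steps, for a constant J.

The machine M has one track for a configuration of M₂, with the head and state marked on the tape. It also has J binary clock tracks. It works in *rounds*, each consisting of a fixed even number ρ of full sweeps, alternately rightwards and leftwards. A sweep takes N steps, including the final blocked step. The sweep number is kept in the finite control. Each round ends at the left end in a state q₀ that is entered at no other time.

A round acts as follows.

- Suppose some clock track contains a 0. In the first such track, change the leftmost 0 to 1, and fill all earlier clock tracks with 0. Also simulate one step of M₂, unless its track is malformed or halted.
- Otherwise, fill all clock tracks with 0. Read a word w ∈ Δ^N from the tape of M₂, treating symbols outside Δ as a fixed letter of Δ. Reset M₂ to its initial configuration on w.

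A fixed number of sweeps suffices: one collects the finitely many bits of information needed, and the others make the changes.

Write [w] for the configuration just after a reset with word w, and call such configurations *clean*. If clock track j contains a_j ones, a round of the first kind increases ∑ a_j(N+1)^{j−1} by exactly 1. Put Λ = ρN(N+1)^J. It follows that every configuration reaches a clean one within ρN + Λ steps. Also, [w] reaches [g(w)] in exactly Λ steps, with no clean configuration in between.

Given C, let t ≥ 0 be least such that MᵗC is clean. Say MᵗC = [w], where w has string x and counter k. Define

λ(C) = x,  T_N = b^N Λ,  θ(C) = kΛ − t mod T_N.

These are computable in polynomial time, and (a) and (c) follow directly.

In (b), necessity follows from (a). For sufficiency, both orbits enter the cycle through [w_{μ(λ(C))}]. This cycle has length T_N, and θ increases by 1 at each step along it. So θ is injective on the cycle, and the two orbits eventually coincide. ∎

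### The local rule

Write a configuration of M as a word. Cells left of the head are marked ◁, and cells right of it are marked ▷. The head cell carries the state and has type •. Let Σ be the resulting alphabet together with a *wall* symbol #.

A word over Σ is *legal* if every pair of consecutive letters has one of the types

#◁, #•, ◁◁, ◁•, •▷, •#, ▷▷, ▷#.

In a legal word, the letters between consecutive walls form a configuration. A legal word without walls has at most one head. Every finite legal word is a factor of some word #C₁#⋯#C_r#.

One step of M is given by a local rule f: Σ³ → Σ, which returns the new middle letter and leaves walls fixed. On illegal triples, let f return the middle letter. Then:

- f(abc) = # if and only if b = #;
- f(abc) = b if abc contains no head;
- if abcd is legal, then so is f(abc)f(bcd).

Define commuting operators on Σ^ℤ by

(Sy)(k) = y(k−1),  (Ψy)(k) = f(y(k−1)y(k)y(k+1)),  Φ = SΨ.

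On a legal sequence, Ψ applies M to every configuration between consecutive walls. Write y ≐ y′ if y(k) = y′(k) for all large k. One-sided sequences are extended arbitrarily to the left when an operator is applied.

## 4. The digraph D

Let Q be the set of legal words of length 3. For ℓ ∈ Q and o = abc ∈ Q, put

F(ℓ,o) = b c f(ℓ),

provided this word is legal. Otherwise F(ℓ,o) is undefined.

The vertices of D are the triples (p,ℓ,o) ∈ ℤ₃ × Q × Q for which F(ℓ,o) is defined. We call p the *phase* and F(ℓ,o) the *value*. Informally, ℓ is the last value read from an in-neighbour, and o is the vertex's previous value. There is an arc (p,ℓ,o) → (p′,ℓ′,o′) exactly when

- p′ = p+1 and ℓ′ = F(ℓ,o), or
- p′ = p−1 and ℓ′ = o.

Until the end of Section 6, G is a weakly connected smooth digraph with n vertices that admits a D-colouring. In particular, G has no loops.

For a colouring v ↦ (p_v,ℓ_v,o_v), put Y_v = F(ℓ_v,o_v). Its *state* is the family (p_v,ℓ_v,Y_v), indexed by the vertices. Of two adjacent vertices u and v, call u *earlier* if p_v = p_u+1. A vertex is *ready* if it is earlier than all its neighbours.

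A ready vertex v can *fire* if all its in-neighbours have the same value ℓ and F(ℓ,Y_v) is defined. Firing replaces its entry in the state by

(p_v+2, ℓ, F(ℓ,Y_v)).

A *descendant* of a state is the result of zero or more firings.

**Lemma 5.** Two D-colourings of G are equivalent if and only if their states have a common descendant.

*Proof.* Once the state is fixed, each remaining constraint involves only one of the words o_v. So two colourings with the same state are equivalent: change these words one at a time.

A firing is realised by recolouring v with (p_v+2,ℓ,Y_v). The incoming arcs remain valid by the choice of ℓ. For an outgoing arc v → z, we had ℓ_z = Y_v because v was earlier, and this is what the new colour requires. This proves sufficiency.

Now consider any move, at a vertex v. Suppose first that p_v is unchanged. An in-neighbour determines ℓ_v, and an out-neighbour determines either Y_v or o_v. So the state is unchanged.

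Suppose instead that p_v changes. Then all neighbours of v have the third phase. After reversing the move if necessary, v is ready before the move. The new ℓ_v must equal the value of every in-neighbour. For an out-neighbour z, the new o_v must equal ℓ_z, which is the old Y_v. So the move is a firing.

Thus equivalent colourings have states joined by firings and reversed firings. Two distinct vertices that can both fire are nonadjacent, so they can fire in either order with the same result. This diamond property implies that any two descendants of a state have a common descendant. Induction along the sequence of moves finishes the proof. ∎

## 5. A run stops quickly or never

Different branches of G might appear able to agree for exponentially long and then block each other. The following lemma, in the spirit of the Fine–Wilf periodicity theorem, excludes this.

**Lemma 6.** Let A and B be commuting operators on Σ^ℤ whose outputs at position k depend only on positions k−W,…,k−1. Suppose that y(k) = (Ay)(k) and y′(k) = (By′)(k) for all k ≥ k₀. If y and y′ agree on [k₀,k₀+2W), then they agree on [k₀,∞).

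*Proof.* Put z = By. For k ≥ k₀+W we have

(Az)(k) = (BAy)(k) = (By)(k) = z(k).

On [k₀+W,k₀+2W) we have z = By′ = y′ = y. So z and y obey the recurrence A and agree on W consecutive positions. Hence z = y on [k₀+W,∞).

This says that y obeys the recurrence B there. So does y′, and the assumed agreement propagates forever. ∎

Given a state, define the *delay* of an arc u → v by ε(uv) = 0 if u is earlier, and ε(uv) = 1 otherwise. Adjacent vertices fire alternately. After each vertex v has fired a(v) times, the delay of u → v is

ε(uv) + a(u) − a(v) ∈ {0,1}.  (1)

In particular, the k-th firing of v occurs when u has fired exactly k − ε(uv) times.

Put W = 3n. Call a state *live* if it admits a sequence of 10n² firings.

**Lemma 7.** Every live state has the following properties.

- **(a)** In each descendant, some vertex is ready, and every ready vertex can fire.
- **(b)** Each vertex v has a legal *stream* y_v(k), k ≥ −2, such that its value after its k-th firing, in any firing sequence, is Y_v(k) := y_v(k−2)y_v(k−1)y_v(k). For every arc u → v,

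  y_v(k) = (S^{ε(uv)} Φ y_u)(k) for k ≥ 1.  (2)

- **(c)** For each v there is a directed cycle, depending only on G and v, whose length m and total delay e satisfy 1 ≤ e ≤ m ≤ n and

  y_v(k) = (SᵉΦᵐ y_v)(k) for k ≥ W.  (3)

- **(d)** Every vector a of nonnegative integers satisfying (1) on all arcs is the vector of firing counts of some firing sequence.

*Proof.* Fix a sequence of 10n² firings. The counts of adjacent vertices differ by at most 1, so every vertex fires at least 9n = 3W times.

The order of first firings shows that the relation "earlier" is acyclic. It stays acyclic in all descendants, since a firing turns a minimal vertex into a maximal one. Hence a ready vertex always exists. Also, every directed cycle of G has an arc of delay 1.

Choose an in-neighbour π(v) of each v, independently of the state. Define y_v(−2)y_v(−1)y_v(0) to be the initial value of v. For k ≥ 1, define y_v(k) by (2) with u = π(v). This recursion is well founded: order first by k and then by first firing. By induction, whenever v fires for the k-th time, its new value is Y_v(k).

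*The recurrence.* Following π from v leads in j steps to a vertex z on a directed cycle of length m, with j+m ≤ n. Let e be the total delay of this cycle, and put A = SᵉΦᵐ.

Each factor S^εΦ looks back at most three positions. Composing the defining equations gives y_z(k) = (Ay_z)(k) for k ≥ 3m. It also gives y_v(k) = (By_z)(k) for k ≥ 3j, where B is a product of j such factors. For k ≥ 3(j+m), therefore,

(Ay_v)(k) = (ABy_z)(k) = (BAy_z)(k) = y_v(k).

This proves (c). Since e ≥ 1, the output of A at k depends only on positions k−W,…,k−1.

*In-neighbours agree forever.* Let u and u′ be in-neighbours of v. Since v fired 3W times, the sequences S^{ε(uv)}y_u and S^{ε(u′v)}y_{u′} agree on [−1,3W]. For k ≥ W+1, each obeys a recurrence of the form (3), and the two operators commute. By Lemma 6 they agree at all k ≥ −1.

So (2) holds on every arc, and the in-neighbours of a ready vertex always have equal values.

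*F is always defined.* The first firing of v is known to be possible. Suppose v is ready for its k-th firing, with k ≥ 2. Put u = π(v) and i = k − ε(uv). Both Y_u(i−1) and Y_u(i) have occurred as values of u, so together they form a legal word of length 4. Hence y_v(k−1)y_v(k) is legal, and v can fire. This proves (a). Firing can therefore continue forever, and by (1) every vertex then fires infinitely often. This completes (b).

For (d), suppose we have reached counts a′ ≤ a with a′ ≠ a. Among the vertices with a′(v) < a(v), choose v minimal in the current relation "earlier". Any earlier neighbour z would have a′(z) = a(z), and then a would violate (1) on an arc between z and v. So v is ready. Fire it and repeat. ∎

Greedy firing now decides in polynomial time whether a state is live. If it is not, greedy firing finds a descendant in which nothing can fire. This terminal descendant is unique, by the diamond property.

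By Lemma 5, two non-live states are equivalent exactly when their terminal descendants are equal. By Lemma 7(a), a live state is never equivalent to a non-live one.

## 6. Comparing live states

### The shape of a stream

Let y be a legal sequence satisfying (3), and put L = e+m. Then

y(k) = (Ψᵐy)(k−L) for k ≥ W.

In particular, for k ≥ W, position k is a wall exactly when position k−L is. There are two cases.

**With walls.** Suppose y(k₀) = # for some k₀ ∈ [W,W+L). Write the letters on [k₀,k₀+L) as #C₁#⋯#C_r. For every i ≥ 0, the letters on [k₀+iL,k₀+(i+1)L) are then

#M^{mi}C₁ # ⋯ #M^{mi}C_r.  (4)

**Without walls.** Otherwise there is no wall from position W on, and so there is at most one head there. One of [W,2W) and [2W,3W) contains no head. If the W positions before k contain no head, the recurrence gives y(k) = y(k−L). By induction, for every k ≥ 3W the letter y(k) is not a head and equals y(k−L).

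**Lemma 8.** If y and y′ are shifts of streams of live states and Φy ≐ Φy′, then y ≐ y′.

*Proof.* We have Ψy ≐ Ψy′, so y and y′ eventually have the same walls. If they eventually have none, then y ≐ Ψy ≐ Ψy′ ≐ y′.

Otherwise, (4) shows that all sufficiently late configurations in both sequences are periodic points of M, because there are finitely many configurations of each length. Any map is injective on its periodic points. ∎

### A criterion at one vertex

Fix a vertex v₀. Primes denote the data of a second state.

**Lemma 9.** Two live states have a common descendant if and only if some d: V(G) → ℤ satisfies:

- **(i)** d(u) − d(v) = ε′(uv) − ε(uv) for every arc u → v;
- **(ii)** d(v₀) ≡ p_{v₀} − p′_{v₀} (mod 3);
- **(iii)** y_{v₀}(k+d(v₀)) = y′_{v₀}(k) for all large k.

*Proof.* Suppose that firing counts a and a′ lead to the same state, and put d = a − a′. Condition (i) follows from (1). Condition (ii) holds because each firing subtracts 1 from the phase. Continuing from the common state gives (iii).

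Conversely, put z_v(k) = y_v(k+d(v)). By (2) and (i), every arc u → v satisfies

z_v ≐ S^{ε′(uv)}Φz_u  and  y′_v ≐ S^{ε′(uv)}Φy′_u.

By Lemma 8, z_u ≐ y′_u holds if and only if z_v ≐ y′_v does. Since G is weakly connected, (iii) gives z_v ≐ y′_v for all v.

For a large integer t, take a(v) = t+d(v) and a′(v) = t. By (i) and Lemma 7(d), both vectors are realised by firing sequences. The resulting states have the same delays. By (ii) they have the same phase at v₀, and hence the same phases everywhere. Their values agree because t is large. Finally, for an in-neighbour u of v, their entries ℓ_v are

Y_u(t+d(v)−ε(uv)) = Y_u(t+d(u)−ε′(uv))  and  Y′_u(t−ε′(uv)),

and these also agree. ∎

**Proposition 10.** Recol(D) on smooth inputs reduces monotonically to R.

*Proof.* Take the conjunction over the weak components of the input. Section 5 handles a component unless both states are live, so assume that they are.

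Solve (i) along a spanning tree and check the other arcs. If there is no solution, answer no. Otherwise d is determined up to an additive constant, so d(v₀) can be chosen freely. Moreover, every directed cycle has the same total delay in both states. Thus y = y_{v₀} and y′ = y′_{v₀} satisfy (3) with the same m and L. Their first O(n) letters can be computed by simulation.

Write d(v₀) = h + 3Lj, with 0 ≤ h < 3L and j ∈ ℤ. Take the disjunction over the L values of h allowed by (ii). For each of them, put z(k) = y(k+h). This sequence also satisfies (3). We must decide whether some j satisfies

z(k+3Lj) = y′(k) for all large k.  (5)

If z and y′ have different wall positions in [W,W+L), then (5) fails for every j. If neither has a wall there, then (5) holds exactly when they agree on [3W,3W+L).

Otherwise, decompose both sequences as in (4), starting at the same wall. This gives configurations C_s and C′_s of equal length N_s, for 1 ≤ s ≤ r. Condition (5) says that

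M^{m(i+3j)}C_s = M^{mi}C′_s

for all s and all large i. By Lemma 4(a,b), this is equivalent to

λ(C_s) ≈ λ(C′_s)  and  θ(C_s) + 3mj ≡ θ(C′_s) (mod T_{N_s})  for all s.

The congruences form a linear system in the single unknown j, with coefficients of polynomial bit length. The extended Euclidean algorithm decides its solvability in polynomial time. The remaining conditions do not involve j, and they form a conjunction of queries to R. ∎

## 7. Proof of Theorem 1

Construct H and H° from D as in Section 2. Lemma 3 and Proposition 10 give the monotone reductions to R. Every step of the construction is effective.

For the other direction, Lemma 3 shows that it suffices to reduce R to Recol(D) on directed cycles of length divisible by 6.

Let x and x′ have equal length. Choose the largest N ≡ 2 (mod 6) with ν(N) = |x|. Since κ ≥ 4, this N exists, is at least 14, and is polynomial in |x|. Put m = N−2 and L = m+3 = N+1.

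Let G be the directed cycle v₀ → ⋯ → v_{m−1} → v₀. Give its first three arcs delay 1 and all other arcs delay 0. The corresponding phase increments sum to m−6 ≡ 0 (mod 3), so they define phases p_v with p_{v₀} = 0.

By Lemma 4(c), compute C of length N with λ(C) = x and θ(C) = 0. Define a legal sequence z ∈ Σ^ℤ whose letters on [(i−2)L,(i−1)L) are #M^{mi}C for i ≥ 0, and #C for i < 0. Then

z(k) = (S³Φᵐz)(k) for k ≥ −L.

Put z_{v₀} = z. Along the arcs u → v of the path v₀ → ⋯ → v_{m−1}, define z_v = S^{ε(uv)}Φz_u. All these sequences are legal. On the closing arc, the same equation holds for k ≥ −L.

Write Z_v(k) = z_v(k−2)z_v(k−1)z_v(k). If u is the predecessor of v, set

α_x(v) = (p_v, Z_u(−ε(uv)), Z_v(−1)).

This is a vertex of D with value Z_v(0). On an arc of delay 0, ℓ_v is the value Z_u(0) of u. On an arc of delay 1, ℓ_v = Z_u(−1) = o_u. So α_x is a D-colouring. It is computable in polynomial time, since it depends only on letters of z within distance O(m) of 0.

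Both delays occur on the cycle, so "earlier" is acyclic. Each vertex has only one in-neighbour, and all the sequences z_v are legal. By induction, every ready vertex can fire, and its successive values are Z_v(k). Hence the state is live, with stream z at v₀.

Construct C′, z′ and α_{x′} from x′ in the same way.

If x ≈ x′, then z ≐ z′ by Lemma 4(b). Lemmas 5 and 9, with d = 0, give α_x ∼ α_{x′}.

Conversely, if α_x ∼ α_{x′}, then some shift of z eventually equals z′. Hence MⁱC = MʲC′ for some i and j, and Lemma 4(a) gives x ≈ x′. ∎

## 8. Proof of Theorem 2

By Theorem 1, it suffices to find suitable reconfiguration problems. For a set I of lengths, decidable in polynomial time from unary input, let R_I be obtained from R by deleting all E-edges at lengths outside I. This is again a reconfiguration problem, and it reduces to R.

**(a)** If P = PSPACE, every Recol(H) is in P. Otherwise, start with a PSPACE-complete reconfiguration problem R, such as Recol(K₄) [1]. We apply Ladner's delayed diagonalisation [7] with the following requirements.

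- Requirement 2i: the i-th clocked polynomial-time machine does not decide R_I.
- Requirement 2i+1: the i-th clocked polynomial-time oracle machine, with oracle R_I, does not decide R.

Put h(0) = 0, and let n ∈ I exactly when h(n) is even. To define h(n+1), run n steps of an exhaustive search for an input witnessing requirement h(n). This search needs only h(0),…,h(n). Put h(n+1) = h(n)+1 if a witness is found, and h(n+1) = h(n) otherwise. Then I is decidable in polynomial time.

If h stabilised at an even value, R_I would differ finitely from R and so would lie outside P. If h stabilised at an odd value, R_I would lie in P, and R would not reduce to it. In either case a witness would exist and would eventually be found, a contradiction.

So all requirements hold. Thus R_I ∉ P, and R does not Turing-reduce to R_I. The argument used only that R is a reconfiguration problem outside P. Repeating it gives an infinite strictly descending chain.

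**(b)** Fix k and the first quantifier. For a closed prenex Boolean formula ψ with k alternating quantifier blocks, define a graph Γ(ψ) with two terminals recursively.

- If there are no quantifiers, take two terminals, adjacent exactly when ψ is true.
- If ψ = ∃a ψ_a, take disjoint copies of all Γ(ψ_a). Join a new first terminal to all their first terminals, and a new second terminal to all their second terminals.
- If ψ = ∀a ψ_a, link the copies in series by edges, in lexicographic order of a, between two new terminals.

The terminals are connected exactly when ψ is true. A vertex is named by ψ, an assignment to some initial blocks, and a bit selecting a terminal. Pad the names to a length depending only on ψ. Adjacency is decidable in polynomial time, so this defines a reconfiguration problem that is hard for the chosen class Σₖᵖ or Πₖᵖ.

For membership, take two vertices of the same Γ(ψ); all other inputs are trivial. Mark the at most 2(k+1) recursive copies that contain one of them. In each marked copy, the unmarked children form one parallel bundle or at most three runs in series.

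Replace each bundle or run by a single possible edge. For a bundle, the edge is present when some child formula is true. For a run, it is present when all child formulas are true. Each of these conditions lies in the chosen class, and reachability is a monotone function of O(k) of them.

The classes Σₖᵖ and Πₖᵖ are closed under monotone reductions. For Σₖᵖ, guess a sufficient set of true queries and verify them; Πₖᵖ is dual. So the reconfiguration problem is complete for the class, and so are the recolouring problems given by Theorem 1.

**(c)** Let E join two adjacency matrices when one arises from the other by exchanging two vertex names. Then ≈ is graph isomorphism.

**(d)** The recolouring problem of a finite relational structure is a reconfiguration problem.

**(e)** Let R be PSPACE-complete. For a Turing machine U, let I be the set of n such that U halts on empty input within n steps. If U never halts, then R_I is in P. Otherwise R_I differs finitely from R and is PSPACE-complete. The target graph for R_I is computable from U, so distinguishing the two cases would decide the halting problem. ∎

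The graphs constructed here are large. Dichotomies for restricted classes of targets, such as planar graphs, remain possible.
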